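\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathrm H}
\newcommand{\W}{\mathrm W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\ii}{\mathbf i}

\title{A two--parameter scaling limit of Macdonald processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
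We construct an edge scaling limit of Macdonald processes that retains both Macdonald parameters, and we show that it degenerates to the KPZ line ensemble, to the Airy line ensemble, and to the Airy$_\beta$ point process for every $\beta>0$. The main step solves the moment problem for multilevel observables: together with reflection positivity, their averages determine the law. In particular, within this class the delta Bose gas moments characterize the narrow wedge KPZ equation at a fixed time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since their introduction in \cite{BC}, Macdonald processes have led to edge scaling limits along two main routes. On the first, one sets $t=0$ or $q=0$ and arrives at directed polymers, the Kardar--Parisi--Zhang (KPZ) equation \cite{ACQ}, \cite{BCF}, and the KPZ line ensemble \cite{OW}, \cite{CH}. On the second, one sends $q\to1$ with $t=q^{\beta/2}$ and arrives at general $\beta$ random matrices and Jack measures, whose edges are described by the Airy$_\beta$ process \cite{RRV}, \cite{GH}, \cite{GXZ}, \cite{X}. Each route gives up one parameter before the system becomes large. In this paper we construct an edge limit which depends on both, and we recover the two theories on its boundary.

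The multilevel contour integrals of Borodin, Corwin, Gorin and Shakirov \cite{BCGS} make it easy to guess the moments of such a limit. The obstacle is their growth: the $k$th moment of the stochastic heat equation is about $e^{Tk^3/24}$, far beyond Carleman's condition. This is why the replica computations \cite{CLR}, \cite{Do} are not proofs. The Fredholm determinants of \cite{BC}, \cite{BCGS} avoid the obstacle, but each handles one observable at one level. Tsai \cite{T} and Parekh \cite{P} characterized stochastic heat flows by moments, assuming the whole flow with its composition law and independent increments. We show that the moments at a single time suffice, once they are known at all spatial points and the process is reflection positive.

\medskip

Let us state the results. Fix $\theta\in(0,\infty]$ and $T>0$, and set
$$
\W(u)=\frac{u\,(u+\theta-1)}{(u-1)(u+\theta)},\qquad
d\mu_r(z)=\frac1{r!}\prod_{k\ne l}\frac{z_k-z_l}{1+(z_k-z_l)/\theta}\ \prod_{k=1}^r\frac{dz_k}{2\pi\ii},
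$$
with the obvious limits at $\theta=\infty$. For $s_1\le\dots\le s_m$ and $r_1,\dots,r_m\ge1$ we look for random variables with
\begin{equation}\label{moments}
\E\prod_{j=1}^m Z_{r_j}(s_j)=\int\cdots\int\prod_{i<j}\prod_{k,l}\W(\zeta^i_k-\zeta^j_l)\ \prod_{j=1}^m\Big(\prod_{k=1}^{r_j}e^{T(\zeta^j_k+s_j)^2/2}\Big)d\mu_{r_j}(\zeta^j).
\end{equation}
Here $\zeta^j_k$ runs over $\sigma_j+\ii\R$, and $\sigma_j>\sigma_{j+1}+1$. For $\theta=\infty$ and $r_j=1$ these are the delta Bose gas formulas for $e^{Ts^2/2}\cZ(T,Ts)$, where $\partial_T\cZ=\frac12\partial_X^2\cZ+\xi\cZ$ is the stochastic heat equation with $\cZ(0,\cdot)=\delta_0$.

Call a process $Y=(Y_r(s))_{s\in\R}$ \emph{reflection positive} if its law is invariant under shifts of $s$ and under $s\mapsto-s$, and
$\E\big[F(Y(\cdot))F(Y(-\,\cdot))\big]\ge0$
for every bounded continuous real function $F$ of finitely many $Y_r(s)$ with $s\ge0$. Any function of a stationary reversible Markov process is of this kind. Throughout, laws of processes and their convergence refer to finite--dimensional distributions.

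\begin{theorem}\label{T1}
There is a unique nonnegative reflection positive process $(Z_r(s))_{r\ge1,\,s\in\R}$ satisfying \eqref{moments}. Its component $Z_1$ is the unique nonnegative reflection positive process satisfying \eqref{moments} with all $r_j=1$.

Almost surely $Z_r(s)>0$. If $\theta<\infty$, there are real random variables $a_1(s)\ge a_2(s)\ge\cdots$ such that $Z_r(s)=\theta^{r^2}e_r\big(e^{a_1(s)},e^{a_2(s)},\dots\big)$, where $e_r$ is the elementary symmetric function.
\end{theorem}

Now let $q=e^{-\eps}\to1$ and $\log t/\log q\to\theta$. For a partition $\lambda$ and a constant $c>0$ put
\begin{equation}\label{Zeps}
x_i(\lambda)=q^{-\lambda_i}t^{i-1},\qquad \vartheta=\frac{1-t}{\eps},\qquad
Z^\eps_r(\lambda)=\vartheta^{r^2}\,t^{-r(r-1)/2}\,e_r\big(x(\lambda)/c\big).
\end{equation}
At $t=0$ this means $\eps^{-r^2}c^{-r}q^{-\lambda_1-\dots-\lambda_r}$. The next theorem concerns \emph{balanced} Macdonald processes, in which the two specializations at each level agree up to a dilation. Examples are the Plancherel process and the Hall--Littlewood plane partitions of \cite{V}.

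\begin{theorem}\label{T2}
Let $(\lambda^1,\dots,\lambda^m)$ be balanced Macdonald processes in the regime $(\theta,T)$ at $s_1,\dots,s_m$, with centering constants $c_1,\dots,c_m$ (Definition \ref{regime}). Then $Z_r^\eps(\lambda^j)\to Z_r(s_j)$ in distribution, jointly in $r$ and $j$. Moreover, with $Z_0=1$, we have the joint convergence
\begin{align*}
\eps\lambda^j_r-\log c_j&\to a_r(s_j)&&\text{if }\theta<\infty,\\
\eps\lambda^j_r-\log c_j+(2r-1)\log\eps^{-1}&\to\log\big(Z_r(s_j)/Z_{r-1}(s_j)\big)&&\text{if }t=0.
\end{align*}
\end{theorem}

To describe the degenerations, let $\widetilde\cZ_r(T,X)$ be the mean one partition function of $r$ non--intersecting Brownian bridges from $(0,0)$ to $(T,X)$ in white noise, defined by its chaos series in \cite{OW}. Let $(\mathcal A_i)$ be the stationary Airy line ensemble. Let $\mathfrak a^\beta_1>\mathfrak a^\beta_2>\cdots$ be the Airy$_\beta$ point process, i.e., the negatives of the eigenvalues of $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}B'(x)$ on the half--line \cite{RRV}.

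\begin{theorem}\label{T3}
The law of $(Z_r(s))$ is continuous in $(\theta,T)\in(0,\infty]\times(0,\infty)$. Further:
\begin{enumerate}[(I)]
\item For $\theta=\infty$ the process $(Z_r(s))$ has the law of $(m_r\widetilde\cZ_r(T,Ts))$, where
$$m_r=(2\pi T)^{-r/2}T^{-r(r-1)/2}\textstyle\prod_{j<r}j!.$$
As $\theta\to\infty$, the process $a_r(s)+(2r-1)\log\theta$ converges to the corresponding $\log(Z_r(s)/Z_{r-1}(s))$.
\item For $\theta=1$ the process $(a_i(s))$ has the law of $\big((T/2)^{1/3}\mathcal A_i((T/2)^{1/3}s)-T/24\big)$.
\item For $\theta=\beta/2<\infty$ and $T\to0$, the sequence $\big((\theta^2T/2)^{-1/3}a_i(0)\big)_{i\ge1}$ converges in distribution to $(\mathfrak a^\beta_i)_{i\ge1}$.
\end{enumerate}
\end{theorem}

By \cite{Ni}, the curves $\log(Z_r/Z_{r-1})$ in (I), written in the variable $X=Ts$ and lowered by $X^2/2T$, form the KPZ line ensemble of \cite{CH}. Hence the horizontal slices of Hall--Littlewood plane partitions converge to the KPZ line ensemble. This is the finite--dimensional form of the second conjecture in \cite[Section 1.4]{Di}. We prove it with the centering of Theorem \ref{T2}, in which the spacing $2\log\eps^{-1}$ between consecutive curves differs from the one printed there.

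The authors of \cite{BCGS} asked about asymptotics of their general $(q,t)$ Fredholm determinant. Its observable, taken for the first rows, survives in our limit, and its average does not depend on $\theta$.

\begin{theorem}\label{T4}
For $\theta<\infty$ and $u\ge0$,
$$
\E\prod_{i\ge1}\big(1+ue^{a_i(0)}\big)^{-\theta}=\E\,e^{-u\cZ(T,0)}=\det\big(I-f_uK_{\rm Airy}\big)_{L^2(\R)},\qquad
f_u(x)=\frac{u}{u+e^{T/24-(T/2)^{1/3}x}}.
$$
Equivalently, $\cZ(T,0)$ has the law of $\sum_i\gamma_ie^{a_i(0)}$, where the $\gamma_i$ are Gamma$(\theta)$ variables, independent of each other and of $(a_i)$.
\end{theorem}

The second equality is due to \cite{ACQ}. The case $\theta=1$ of the first is the identity of \cite{BG}, see also \cite{GSo}.

{\bf Remark.} Three things are not proved here: tightness in spaces of continuous paths, a multi--point (in $s$) version of Theorem \ref{T3}(III), and convergence in law of general unbalanced processes, for which we only obtain convergence of moments.

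\medskip

Our approach is to view the observables as operators in a Fock space, as in \cite{FHHSY}, \cite{K}, and to prove that their limits are essentially self--adjoint on the vectors seen by the moments. The link between self--adjointness and moment problems is classical \cite{Fu}, and so are the Hilbert space attached to reflection positivity \cite{OS} and the use of $L^p$ bounds on a semigroup to prove self--adjointness \cite{SH}. Two further observations drive the proof. The integrands of \cite{BCGS} are positive operators on a suitable contour, which controls low frequencies. And if replicas are placed along an arithmetic progression rather than at one point, then analytic continuation in their number is legitimate.

\section{General definitions}

\subsection{Macdonald processes}

We use the notation of \cite[Chapter VI]{M}, with $0<q<1$ and $0\le t<1$. Specializations of the algebra $\Lambda$ of symmetric functions are added by adding their values on the power sums $p_k$, and dilated by $p_k(x\rho)=x^kp_k(\rho)$. A specialization is \emph{nonnegative} if it is so on all $P_{\lambda/\mu}$. Put
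$$
\Pi(X;Y)=\sum_\lambda P_\lambda(X)Q_\lambda(Y),\qquad
\HH(u;X)=\exp\Big(\sum_{k\ge1}\frac{1-t^k}{k}u^kp_k(X)\Big),
$$
and $\Psi_{\lambda,\mu}(A;B)=\sum_\nu P_{\lambda/\nu}(A)Q_{\mu/\nu}(B)$. Suppose that $\rho_1^+$, $\rho^+_{j+1}-\rho_j^+$, $\rho^-_j-\rho^-_{j+1}$ and $\rho_m^-$ are nonnegative. The \emph{Macdonald process} gives $(\lambda^1,\dots,\lambda^m)$ probability proportional to
\begin{equation}\label{process}
P_{\lambda^1}(\rho_1^+)\prod_{j=1}^{m-1}\Psi_{\lambda^{j+1},\lambda^j}\big(\rho^+_{j+1}-\rho^+_j;\rho^-_j-\rho^-_{j+1}\big)\,Q_{\lambda^m}(\rho^-_m).
\end{equation}
If $\rho^\pm_j=\rho^\pm_{j+1}$ then $\lambda^j=\lambda^{j+1}$, so we may repeat levels freely.

We need two formal identities from \cite{BCGS}. By \cite[Proposition 3.8]{BCGS},
\begin{equation}\label{single}
\sum_\lambda e_r(x(\lambda))P_\lambda(X)Q_\lambda(Y)=\frac{\Pi(X;Y)}{r!}\oint\cdots\oint\det\Big[\frac1{v_k-tv_l}\Big]\prod_{k=1}^r\HH(v_k;X)\HH\big((qv_k)^{-1};Y\big)\frac{dv_k}{2\pi\ii},
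\end{equation}
with all $v_k$ on one circle around $0$. By \cite[Theorem 3.10 and Corollary 3.11]{BCGS}, the average of $\prod_je_{r_j}(x(\lambda^j))$ under \eqref{process} is obtained as follows. Take one integral \eqref{single} for each level, without the factor $\Pi$ and with $(X,Y)=(\rho_j^+,\rho_j^-)$, on circles of radii $R_{j+1}<qR_j$. Then insert, for each variable $v$ and each variable $v'$ of a later level, the factor
\begin{equation}\label{cross}
\frac{(1-v'/v)(1-tv'/(qv))}{(1-v'/(qv))(1-tv'/v)}.
\end{equation}

Substitute $v_k=q^{-1/2}e^{\eps z_k}$, with $\operatorname{Re}z_k=\sigma$ and $|\operatorname{Im}z_k|\le\pi/\eps$. By the Cauchy determinant formula,
\begin{equation}\label{mueps}
\frac{\vartheta^{r^2}t^{-r(r-1)/2}}{r!}\det\Big[\frac1{v_k-tv_l}\Big]\prod_k\frac{dv_k}{2\pi\ii}
=\frac1{r!}\prod_{k<l}\frac{d_{kl}^2}{1+t\vartheta^{-2}d_{kl}^2}\prod_k\frac{dz_k}{2\pi\ii}=:d\mu^\eps_r(z),
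\end{equation}
where $d_{kl}=2\eps^{-1}\sin(\eps\operatorname{Im}(z_k-z_l)/2)$. In this form the identities extend to $t=0$. The measure $\mu_r^\eps$ is \emph{positive}. Its density is at most $\prod_{k<l}|z_k-z_l|^2$ and converges to that of $\mu_r$.

\subsection{The scaling regime}

Let $\eps\to0$ along a sequence, and let $q=e^{-\eps}$, $t=e^{-\theta_\eps\eps}$, where $\theta_\eps\in(0,\infty]$ and $\theta_\eps\to\theta$.

\begin{definition}\label{regime}
A sequence of Macdonald processes is \emph{in the regime $(\theta,T)$ at $s_1\le\dots\le s_m$} if there are $s^\eps_j\to s_j$ and constants $c_j=c_j(\eps)>0$ with the following property. For every $S>0$ we have $p_k(\rho_j^\pm)=O(q^{Sk})$ as $k\to\infty$ once $\eps$ is small, and the functions
$$
w_j^\eps(z)=c_j^{-1}\,\HH\big(q^{-1/2}e^{\eps(z-s_j^\eps)};\rho_j^+\big)\,\HH\big(q^{-1/2}e^{-\eps(z-s_j^\eps)};\rho_j^-\big)
$$
satisfy
\begin{equation}\label{wconv}
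\sup_{|\operatorname{Re}z|\le S,\ |\operatorname{Im}z|\le\pi/\eps}(1+|z|)^S\,\big|w^\eps_j(z)-e^{Tz^2/2}\big|\to0.
\end{equation}
The processes are \emph{balanced} if $\rho_j^\pm=e^{\pm\eps s_j^\eps}\rho_j$ for some specializations $\rho_j$.
\end{definition}

In the balanced case $s^\eps_j$ increases with $j$, as one sees from $p_1$. Write $c_jw_j^\eps(z)=\exp(\eps^{-2}F_\eps(\eps z))$, where $F_\eps$ is even and $2\pi\ii$--periodic. Suppose that $F_\eps\to F$ uniformly near the imaginary axis, that $F''(0)=T$, and that $F(\ii\phi)<F(0)$ for $0<|\phi|\le\pi$. Then Taylor's formula gives \eqref{wconv}, with $\log c_j=\eps^{-2}F_\eps(0)$. This covers two examples.

\emph{The Plancherel process.} Let $p_k(\rho)=L\delta_{k,1}$, where $2L(1-t)q^{-1/2}\eps^2=T$, and let $\lambda(s)$ have specializations $e^{\pm\eps s}\rho$. Here $F_\eps(u)=T\cosh u$ and $\log c=T\eps^{-2}$. The process $(\lambda(s))_{s\in\R}$ is Markov, stationary and reversible, by \eqref{process} and homogeneity. For $\theta<\infty$ we have $\eps\asymp L^{-1/3}$.

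\emph{Hall--Littlewood plane partitions.} Take the measure of \cite{V}, \cite{Di} with volume weight $e^{-|\pi|/N}$ and Hall--Littlewood parameter $e^{-\eps}$. Its transposed diagonal slices form a Macdonald process with $t=0$. On the diagonal $n\ge0$ the specializations are $e^{\pm n/2N}\rho$, where
$$
p_k(\rho)=(-1)^{k-1}(1-q^k)\frac{e^{-kn/2N}}{2\sinh(k/2N)}.
$$
Fix $\tau>0$, put $b=e^{-\tau/2}$, and let $2\eps^3Nb/(1+b)^2\to T$. The law \eqref{process} is unchanged by $\rho^\pm_j\mapsto b^{\pm1}\rho^\pm_j$. So the diagonals $n_j=\lfloor\tau N+2\eps Ns_j\rfloor$ are balanced and in the regime $(\infty,T)$, with $F(u)$ a positive multiple of $\log(1+be^u)+\log(1+be^{-u})$.

\begin{proposition}\label{Pmom}
In the regime $(\theta,T)$, balanced or not, $\E\prod_jZ^\eps_{r_j}(\lambda^j)$ converges to the right side of \eqref{moments}.
\end{proposition}
\begin{proof}
Dilate all $\rho_j^+$ by $x$ and multiply the multilevel identity by the sum of the weights \eqref{process}. The left side becomes a power series in $x$ with nonnegative coefficients. For small $\eps$ the right side is analytic near $|x|\le1$. Hence the formal identity holds numerically at $x=1$.

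Put $v=q^{-1/2}e^{\eps\zeta}$, with $\operatorname{Re}\zeta=-2j$ on level $j$. The factors \eqref{cross} are bounded and converge to $\W(\zeta-\zeta')$. Now apply \eqref{mueps}, \eqref{wconv} and dominated convergence.
\end{proof}

\subsection{Fock space}

Let $\cF$ be the symmetric Fock space over $L^2((0,\infty),d\kappa)$, with vacuum $\Omega$. Write $(f,\eta)=\int f\eta\,d\kappa$. The exponential vectors satisfy $\langle\Exp f,\Exp\eta\rangle=e^{(\bar f,\eta)}$. The creation, annihilation and (unitary) Weyl operators act by
$$
e^{b^\dagger(f)}\Exp\eta=\Exp(f+\eta),\quad e^{b(f)}\Exp\eta=e^{(f,\eta)}\Exp\eta,\quad
\cU(f)\Exp\eta=e^{-\|f\|^2/2-(\bar f,\eta)}\Exp(f+\eta).
$$
Let $\cN$ and $\cH$ be the second quantizations of $1$ and $\kappa$. Put $\|\psi\|_n=\|e^{n(\cN+\cH)}\psi\|$, and let $\cD$ be the space on which all these norms are finite. The span $\cD_0$ of the $\Exp\eta$ with $\eta$ of bounded support is dense in each norm. From $\|b(f)^n\psi\|\le\|f\|^n\|\cN^{n/2}\psi\|$ and the commutation relations,
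\begin{equation}\label{basic}
\|e^{b(f)}\psi\|\le2\|e^{2\|f\|\sqrt\cN}\psi\|\le2e^{\|f\|^2}\|e^{\cN}\psi\|,\qquad
\|e^{b^\dagger(f)}\psi\|=e^{\|f\|^2/2}\|e^{b(\bar f)}\psi\|.
\end{equation}
In particular $f\mapsto e^{b(f)}e^{-\cN}$ is entire and locally bounded, hence continuous, in operator norm.

Let $\iota_k=\eps^{-1/2}\mathbf 1_{((k-1)\eps,k\eps]}$ and $b_k=b(\iota_k)$. The rule
$$p_k=\Big(k\,\frac{1-q^k}{1-t^k}\Big)^{1/2}b_k^\dagger$$
identifies the completion of $\Lambda$ in the Macdonald scalar product with a tensor factor $\cF_\eps$ of $\cF$. We also regard $\cF_\eps$ as a subspace. Then $\Pi(\,\cdot\,;\rho)=\Exp v(\rho)$, where
$$v(\rho)=\sum_k\Big(\frac{1-t^k}{k(1-q^k)}\Big)^{1/2}p_k(\rho)\,\iota_k.$$
Put $[\kappa]=\eps\lceil\kappa/\eps\rceil$ and let $\cH_\eps$ be its second quantization. On $\Lambda$ this is $\eps$ times the degree, and $\cH\le\cH_\eps\le\cH+\eps\cN$. For a function $f$ of partitions, let $\hat f$ be the operator $P_\lambda\mapsto f(\lambda)P_\lambda$ on its maximal domain, tensored with the identity on the other factor of $\cF$.

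\begin{lemma}\label{Ltransfer}
For a balanced process and bounded real functions $f_j$, put $\cU_j=\cU(v(\rho_j))$ and $\mathbf f_j=\cU_j^*\hat f_j\,\cU_j$. Then
$$
\E\prod_{j=1}^mf_j(\lambda^j)=\big\langle\Omega,\ \mathbf f_1e^{-(s_2^\eps-s_1^\eps)\cH_\eps}\mathbf f_2\cdots e^{-(s_m^\eps-s_{m-1}^\eps)\cH_\eps}\mathbf f_m\,\Omega\big\rangle.
$$
\end{lemma}
\begin{proof}
Write $s,v,v^\pm$ for $s_j^\eps,v(\rho_j),v(\rho_j^\pm)$, and use primes for level $j+1$. Let $C=e^{-(s'-s)[\kappa]}$. The operator $\cU_{j+1}e^{-(s'-s)\cH_\eps}\cU_j^*$ sends $\Exp\eta$ to
$$\mathrm{const}\cdot e^{(v-Cv',\eta)}\Exp(v'-Cv+C\eta).$$
Balance gives $v'-Cv=e^{-s'[\kappa]}(v'^+-v^+)$ and $v-Cv'=e^{s[\kappa]}(v^--v'^-)$. So, up to a constant, this operator has the same matrix elements on $\Lambda$ as
$$
e^{-s'\cH_\eps}\,e^{b^\dagger(v'^+-v^+)}e^{b(v^--v'^-)}\,e^{s\cH_\eps}.
$$
The product of the two middle factors sends $Q_\mu$ to $\sum_\lambda\Psi_{\lambda,\mu}(\rho^+_{j+1}-\rho^+_j;\rho^-_j-\rho^-_{j+1})Q_\lambda$.

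Take each $f_j$ to be the indicator of one partition, and pass to the adjoint of the product. The factors $e^{\pm s\cH_\eps}$ cancel, except at the two ends, where they turn $\cU_1\Omega$ and $\cU_m\Omega$ into multiples of $\Pi(\,\cdot\,;\rho_1^+)$ and $\Pi(\,\cdot\,;\rho^-_m)$. Thus the right side is proportional to \eqref{process}. Both sides sum to $1$.
\end{proof}

\section{The limiting observables}

\subsection{Vertex operators}

Define
$$
g(\kappa)=\Big(\frac{(1-e^{-\theta\kappa})(e^\kappa-1)}{\kappa}\Big)^{1/2}\le e^{\kappa/2},\qquad
g_z(\kappa)=g(\kappa)\sum_{k=1}^re^{z_k\kappa}\quad(z\in\mathbb C^r).
$$
Frullani's integral gives
\begin{equation}\label{frullani}
\exp\int_0^\infty g(\kappa)^2e^{-u\kappa}d\kappa=\W(u),\qquad\operatorname{Re}u>1.
\end{equation}
Let $g^\eps_z$ be given by the same formulas with $\theta_\eps$ and $[\kappa]$. Fix one level of a balanced process in the regime $(\theta,T)$ and drop its index. Set
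\begin{equation}\label{Zop}
\bZ_r=\int\prod_ke^{Tz_k^2/2}\ e^{b^\dagger(g_z)}e^{b(g_{-z})}\,d\mu_r(z),\qquad
\bZ^\eps_r=\int\prod_kw^\eps(z_k)\ e^{b^\dagger(g^\eps_z)}e^{b(g^\eps_{-z})}\,d\mu^\eps_r(z).
\end{equation}
All $z_k$ have the same real part $\sigma\le-1$. Its value is irrelevant, since the densities of $\mu_r$ and $\mu_r^\eps$ depend only on differences. Below, constants do not depend on $\eps$, and each statement holds for $\eps$ small enough.

\begin{proposition}\label{Pop}
\begin{enumerate}[(I)]
\item For each $n\ge0$, the operators $\bZ_r$ and $\bZ_r^\eps$ are bounded from $\|\cdot\|_{n+4}$ to $\|\cdot\|_n$, and $\bZ^\eps_r\to\bZ_r$ in the corresponding operator norm.
\item There is $C_0$ such that $\|\bZ_r^\eps\psi\|\le C_0\|e^{C_0\sqrt\cN+2\cH}\psi\|$.
\item On $\cD$, the operator $\bZ^\eps_r$ agrees with the self--adjoint operator $\cU^*\widehat{Z_r^\eps}\,\cU$, where $\cU=\cU(v(\rho))$.
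\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Gamma_n=e^{n(\cN+\cH)}$. Then
$$
\Gamma_ne^{b^\dagger(f)}\Gamma_{n+1}^{-1}=\Gamma_1^{-1}e^{b^\dagger(e^{(n+1)(1+\kappa)}f)},\qquad
\Gamma_{n+3}e^{b(f')}\Gamma_{n+4}^{-1}=e^{b(e^{-(n+3)(1+\kappa)}f')}\Gamma_1^{-1}.
$$
Take $\sigma=-n-2$, $f=g^\eps_z$ and $f'=g^\eps_{-z}$. The two functions on the right are bounded in $L^2$ uniformly in $z$, and they converge in $L^2$ for each $z$. So (I) follows from \eqref{basic}, \eqref{wconv} and dominated convergence.

For (II) take $\sigma=-1$. By \eqref{basic} it suffices to bound $\|e^{b(f)}\psi\|$ for $f=\overline{g^\eps_z}+g^\eps_{-z}$. Write $e^{b(f)}=e^{-2\cH}e^{b(e^{-2\kappa}f)}e^{2\cH}$, note that $\|e^{-2\kappa}f\|\le C$, and use \eqref{basic} again.

For (III), let $v=v(\rho)$ and let $\eta$ be a finite combination of the $\iota_k$. In \eqref{single}, specialize $Y$ so that $\Pi(\,\cdot\,;Y)=\Exp(v+\eta)$. Multiplication by $\prod_k\HH(q^{-1/2}e^{\eps z_k};X)$ is $e^{b^\dagger(g_z^\eps)}$. Hence, degree by degree,
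\begin{equation}\label{unshifted}
\widehat{Z_r^\eps}\Exp(v+\eta)=c^{-r}\int e^{(g^\eps_{-z},\,v+\eta)}\Exp(v+\eta+g^\eps_z)\,d\mu_r^\eps(z).
\end{equation}
For $\sigma=-1$ the integral converges in norm, so $\Exp(v+\eta)$ lies in the domain. Since $c^{-r}e^{(v,\,g_z^\eps+g^\eps_{-z})}=\prod_kw^\eps(z_k)$, conjugating by $\cU$ gives (III) on $\Exp\eta$. Both operators act trivially on the other factor of $\cF$, so (III) holds on $\cD_0$. By (I) it holds on $\cD$.
\end{proof}

From now on $\bZ_r^\eps$ denotes the self--adjoint operator in (III). It follows that $\bZ_r$ is symmetric and nonnegative on $\cD$, and that it preserves $\cD$. A \emph{word} is a vector
\begin{equation}\label{word}
e^{-s_1\cH}\bZ_{r_1}e^{-(s_2-s_1)\cH}\bZ_{r_2}\cdots e^{-(s_m-s_{m-1})\cH}\bZ_{r_m}\Omega,\qquad m\ge0,\quad 0\le s_1\le\dots\le s_m.
\end{equation}
The same expression formed with $\bZ^\eps_r$ and $\cH_\eps$ converges to it in every norm $\|\cdot\|_n$. By \eqref{frullani} and the substitution $z^j_k=\zeta^j_k+s_j$, the word \eqref{word} equals the integral in \eqref{moments} with the vector $\Exp(\sum_jg_{\zeta^j})$ inserted, provided $\sigma_1\le-1$. In particular, its scalar product with $\Omega$ is the right side of \eqref{moments}.

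\subsection{Continuation in the number of replicas}

\begin{proposition}\label{Pdense}
The words with all $r_j=1$ span a subspace of $\cD$ which is dense in every norm $\|\cdot\|_n$.
\end{proposition}
\begin{proof}
Let $\ell$ be a $\|\cdot\|_n$--continuous linear functional vanishing on these words. Put $|f|_n=\|e^{n(1+\kappa)}f\|$. The function $\Phi(f)=\ell(\Exp f)$ is entire on the Hilbert space with this norm, and $|\Phi(f)|\le Ce^{|f|_n^2/2}$. We must show that $\Phi=0$.

Fix contours with $\sigma_1<-n-1$. For $(s_1,\dots,s_m)$ in an open set we have
$$
\int\cdots\int\Phi\Big(\sum_jg_{\zeta_j}\Big)\prod_{i<j}\W(\zeta_i-\zeta_j)\prod_je^{T\zeta_j^2/2}\,e^{Ts_j\zeta_j}d\zeta_j=0.
$$
The left side is entire in the $s_j$, so the integrand vanishes by Fourier inversion. By analyticity,
\begin{equation}\label{vanish}
\Phi(g_{\zeta_1}+\dots+g_{\zeta_m})=0\qquad\text{for all }m\ge0\text{ and }\operatorname{Re}\zeta_j<-n-1.
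\end{equation}

For $\Delta>0$, real $\zeta\le-n-2$ and $\operatorname{Re}\nu\ge0$, define
$$
\psi_{\zeta,\nu}(\kappa)=g_\zeta(\kappa)\,\frac{1-e^{-\nu\Delta\kappa}}{1-e^{-\Delta\kappa}}.
$$
For an integer $\nu$ this is $g_\zeta+g_{\zeta-\Delta}+\dots+g_{\zeta-(\nu-1)\Delta}$. The fraction has modulus at most $2+\min(|\nu|,2/(\Delta\kappa))$. Therefore
$$
|\psi_{\zeta,\nu}|_n^2\le e^{2n}\int_0^\infty e^{-3\kappa}\Big(8+2\min\Big(|\nu|,\frac2{\Delta\kappa}\Big)^2\Big)d\kappa\le e^{2n}\Big(3+\frac{8|\nu|}\Delta\Big).
$$
Choose $\Delta=8e^{2n}$. For any fixed $f$, the function $\nu\mapsto\Phi(f+\psi_{\zeta,\nu})$ is then $O(e^{|\nu|})$. It is analytic for $\operatorname{Re}\nu>0$ and continuous up to the boundary. By Carlson's theorem, such a function is zero if it vanishes at $\nu=0,1,2,\dots$. Starting from \eqref{vanish} and treating one variable at a time, we get $\Phi(\sum_j\psi_{\zeta_j,\nu_j})=0$ whenever all $\operatorname{Re}\nu_j\ge0$.

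As $\nu\downarrow0$ we have $\psi_{\zeta,\nu}/\nu\to\chi_\zeta:=g_\zeta\cdot\Delta\kappa/(1-e^{-\Delta\kappa})$ in $|\cdot|_n$. The $\chi_\zeta$ span a dense subspace, by uniqueness of Laplace transforms. If $\Phi\ne0$, its lowest nonzero homogeneous component must vanish on all positive combinations of the $\chi_\zeta$. Being a continuous polynomial, it then vanishes identically, a contradiction.
\end{proof}

\subsection{Self--adjointness}

\begin{theorem}\label{Tesa}
The operator $\bZ_r$ is essentially self--adjoint on the span of the words with all $r_j=1$, on $\cD_0$, and on $\cD$.
\end{theorem}
\begin{proof}
Since $\bZ_r\ge0$, Propositions \ref{Pop}(I) and \ref{Pdense} reduce the theorem to the claim that every word $\psi$ lies in the closure of $(1+\bZ_r)\cD$.

We use the Plancherel process. Let $\psi_\eps\in\cF_\eps$ be the prelimit word, and put $f=(1+\bZ_r^\eps)^{-1}\psi_\eps$. In step 1 we cut off the high energies of $f$. In step 2 we bound the number of its low frequency quanta. In step 3 we pass to the limit.

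\smallskip\noindent{\bf Step 1:}
Let $L^p$ refer to the law of $\lambda(0)$, which charges every partition. The map $F\mapsto\cU^*\hat F\,\cU\Omega$ identifies $L^2$ with $\cF_\eps$. Under it, $\bZ_r^\eps$ is multiplication by $Z_r^\eps$. By Lemma \ref{Ltransfer}, $e^{-s\cH_\eps}$ is the symmetric Markov semigroup of $\lambda(s)$. Proposition \ref{Pmom} and H\"older's inequality show that $Z_r^\eps$, $\psi_\eps$ and $f=\psi_\eps/(1+Z_r^\eps)$ are bounded in every $L^p$, $p<\infty$.

Write $\nabla F=F(\lambda(s))-F(\lambda(0))$, so that $\E|\nabla F|^2=2\langle F,(1-e^{-s\cH_\eps})F\rangle$. The vectors $\psi_\eps$ and $\bZ_r^\eps\Omega$ are bounded in $\|\cdot\|_1$, hence $\E|\nabla\psi_\eps|^2+\E|\nabla Z_r^\eps|^2\le Cs$. Also
$$|\nabla f|\le|\nabla\psi_\eps|+|\psi_\eps(\lambda(0))|\min(1,|\nabla Z_r^\eps|),$$
so $\E|\nabla f|^2\le C\sqrt s$ for $s\le1$. Put $f_M=e^{-(\cH_\eps/M)^2}f$ for $M\ge1$. As $(1-e^{-x^2})^2\le C(1-e^{-x})$ for $x\ge0$, we get $\|f-f_M\|_{L^2}\le CM^{-1/4}$.

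A symmetric Markov semigroup extends to a holomorphic contraction semigroup on $L^p$ in the sector $|\arg s|<\frac\pi2(1-|2/p-1|)$, see \cite[Section III.2]{St}. For $p=5/2$ this gives $\|(z-\cH_\eps)^{-1}\|_{L^p\to L^p}\le C/|z|$ on the rays $\arg z=\pm\pi/8$, with an absolute constant. Integrating $e^{-(z/M)^2}-e^{-z/M}$ against the resolvent along these rays shows that $\|f_M\|_{L^{5/2}}\le C$. By interpolation,
\begin{equation}\label{UV}
\|(1+\bZ_r^\eps)(f-f_M)\|\le\|1+Z_r^\eps\|_{L^{18}}\|f-f_M\|_{L^{9/4}}\to0\quad\text{as }M\to\infty,\text{ uniformly in }\eps.
\end{equation}

\smallskip\noindent{\bf Step 2:}
Let $\eps\le\delta\le1/2$, $K=\lceil\delta/\eps\rceil$ and $\cN_\delta=\sum_{k\le K}b_k^\dagger b_k$. We claim that, for a small $\delta$ independent of $\eps$,
\begin{equation}\label{IR}
\|e^{(C_0+1)\sqrt{\cN_\delta}}f\|\le C.
\end{equation}
Write $Z=\widehat{Z_r^\eps}$ and $R=(1+Z)^{-1}$. Both preserve the degree. For matrix elements between polynomials we may take $\sigma=0$ in \eqref{single}. This gives
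$$
\langle u,Zu'\rangle=c^{-r}\int\langle V_zu,V_zu'\rangle\,d\mu^\eps_r(z),\qquad V_z=e^{b(g^\eps_{-z})},\quad z\in(\ii\R)^r,\quad u,u'\in\Lambda.
$$
For an operator $A$ on $\Lambda$, let $A^{(n)}:\Lambda\to\Lambda\otimes(\mathbb C^K)^{\otimes n}$ have components $[b_{k_1},\dots[b_{k_n},A]\dots]$, where $k_i\le K$. Commuting $Z$ with $b_k$ multiplies the integrand by $(\iota_k,g_z^\eps)$, and
$$\sum_{k\le K}|(\iota_k,g^\eps_z)|^2\le r^2\eps Ke^{\eps K}\le\eta^2,\qquad\eta:=3r\sqrt\delta.$$
Since $\mu^\eps_r$ is positive, the Cauchy--Schwarz inequality gives $|\langle u,Z^{(n)}u'\rangle|\le\eta^n\|Z^{1/2}u\|\,\|Z^{1/2}u'\|$. Hence $\|R^{1/2}Z^{(n)}R^{1/2}\|\le\eta^n$.

Iterating $[b_k,R]=-R[b_k,Z]R$ expresses $R^{(n)}$ as a sum over ordered set partitions of $\{1,\dots,n\}$. There are at most $2^nn!$ terms, each of the form $\pm RZ^{(n_1)}R\cdots Z^{(n_l)}R$. Thus $\|R^{(n)}\|\le n!(2\eta)^n$. Conjugation by $\cU$ shifts each $b_k$ by a scalar, so the same bound holds for $(1+\bZ_r^\eps)^{-1}$.

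Let $\mathbf b^nf$ have components $b_{k_1}\cdots b_{k_n}f$, $k_i\le K$. We have $\|\mathbf b^n\psi_\eps\|\le\sqrt{n!}\,\|\psi_\eps\|_1\le C_\eta\,n!\,\eta^n$. The Leibniz rule, which holds degree by degree before conjugation, gives
$$
\big\langle f,\cN_\delta(\cN_\delta-1)\cdots(\cN_\delta-n+1)f\big\rangle^{1/2}=\|\mathbf b^nf\|\le2C_\eta\,n!\,(2\eta)^n.
$$
For integers $x\ge0$ we have $x^n\le2^nx(x-1)\cdots(x-n+1)+(2n)^n$. Expanding the exponential now proves \eqref{IR}, provided $3(C_0+1)\eta<1$. Fix such a $\delta$.

\smallskip\noindent{\bf Step 3:}
Put $f_{M,n}=\mathbf 1_{\cN_\delta\le n}f_M$. Since $\cN\le\cN_\delta+\cH_\eps/\delta$, this vector lies in $\cD$ and $\|f_{M,n}\|_4\le C_{M,n}$. The same inequality, Proposition \ref{Pop}(II) and \eqref{IR} give
$$\|(1+\bZ_r^\eps)(f_M-f_{M,n})\|\le C_Me^{-\sqrt n}.$$
Together with \eqref{UV}, this lets us choose $M$ and then $n$ so that $\|(1+\bZ^\eps_r)f_{M,n}-\psi_\eps\|$ is as small as we like, uniformly in $\eps$. As $\eps\to0$ we have $\psi_\eps\to\psi$, and $\|(\bZ_r-\bZ^\eps_r)f_{M,n}\|\to0$ by Proposition \ref{Pop}(I). The claim follows.
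\end{proof}

From now on $\bZ_r$ denotes the self--adjoint closure.

\begin{lemma}\label{Lker}
The kernel of $\bZ_r$ is trivial.
\end{lemma}
\begin{proof}
For $u\in\cD_0$ we can move the contour in $\langle u,\bZ_ru\rangle$ to $\sigma=0$. Then
$$\langle u,\bZ_ru\rangle=\int\prod_ke^{Tz_k^2/2}\,\|e^{b(g_{-z})}u\|^2d\mu_r(z).$$
If $\eta$ has bounded support, then $e^{b(g_{-z})}\cU(\eta)=e^{(g_{-z},\eta)}\cU(\eta)e^{b(g_{-z})}$, and the scalar is bounded on the contour. So $\|\bZ_r^{1/2}\cU(\eta)u\|\le C_\eta\|\bZ_r^{1/2}u\|$ on the core $\cD_0$. Hence the kernel is invariant under all these Weyl operators, which act irreducibly. It is not all of $\cF$, because $\langle\Omega,\bZ_r\Omega\rangle>0$.
\end{proof}

\section{Convergence and the moment problem}

In this section we prove Theorems \ref{T1} and \ref{T2}.

\subsection{Existence of the limit}

For any balanced process in the regime $(\theta,T)$, we have $\bZ_r^\eps\to\bZ_r$ on the core $\cD$ at each level. Hence $f(\bZ_r^\eps)\to f(\bZ_r)$ strongly for bounded continuous $f$, see \cite[Theorems VIII.20 and VIII.25]{RS}. The contractions in Lemma \ref{Ltransfer} also converge strongly. Therefore
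\begin{equation}\label{law}
\lim_{\eps\to0}\E\prod_jf_j\big(Z^\eps_{r_j}(\lambda^j)\big)=\big\langle\Omega,\ f_1(\bZ_{r_1})e^{-(s_2-s_1)\cH}f_2(\bZ_{r_2})\cdots f_m(\bZ_{r_m})\Omega\big\rangle.
\end{equation}
Levels may be repeated, and Proposition \ref{Pmom} gives tightness and uniform integrability. So the $Z^\eps_r(\lambda^j)$ converge jointly, with all moments, to a limit that depends only on $\theta$, $T$ and the $s_j$.

Applying this to the Plancherel process produces a nonnegative process $(Z_r(s))$ satisfying \eqref{moments}. It is reflection positive because $\lambda(s)$ is a stationary reversible Markov process. By Lemma \ref{Lker} and \eqref{law}, $Z_r(s)>0$ almost surely. The case $t=0$ of Theorem \ref{T2} follows by taking logarithms.

\subsection{Uniqueness}

Let $Y$ be a nonnegative reflection positive process satisfying \eqref{moments}, indexed either by all $r\ge1$ or by $r=1$ alone. In the second case only words with all $r_j=1$ are used below.

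Consider continuous functions $F$ of polynomial growth of finitely many $Y_r(s)$, $s\ge0$. The Hermitian form $\langle F,G\rangle=\E\big[\overline{F(Y(-\,\cdot))}\,G(Y)\big]$ is nonnegative. As in \cite{OS}, let $\mathcal K$ be the Hilbert space obtained by dividing out null vectors and completing. Two kinds of operators act on it.

The shift $\tau_s$, $s\ge0$, is symmetric, so $\|\tau_sF\|^2\le\|F\|\,\|\tau_{2s}F\|$. Iterating and using $\|\tau_sF\|^2\le\E|F|^2$ shows that $\tau_s$ is a contraction. Multiplication by $R_r=(1+Y_r(0))^{-1}$ is a contraction too, since $\|F\|^2-\|R_rF\|^2=\|(1-R_r^2)^{1/2}F\|^2$.

Send the word \eqref{word} to the monomial $\prod_jY_{r_j}(s_j)$. Scalar products on both sides are given by \eqref{moments}. By Proposition \ref{Pdense} we obtain an isometry $J:\cF\to\mathcal K$ with $J\Omega=1$ and $Je^{-s\cH}=\tau_sJ$. For $\psi$ in the span of the words,
$$R_r\,J(1+\bZ_r)\psi=J\psi.$$
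By Theorem \ref{Tesa} the vectors $(1+\bZ_r)\psi$ are dense in $\cF$. Hence $R_rJ=J(1+\bZ_r)^{-1}$.

It follows that $\E\prod_j(1+Y_{r_j}(s_j))^{-1}$ equals the right side of \eqref{law} with $f_j(x)=(1+x)^{-1}$. Repetitions are allowed, so these are all joint moments of a family of bounded variables. They determine the law of $Y$.

\subsection{Particles}\label{Sparticles}

Let $\theta<\infty$. By Skorokhod's theorem we may assume that all $Z^\eps_r(\lambda^j)$ converge almost surely. Fix a level. The numbers $x_i(\lambda)/c$ decrease in $i$ and have a convergent sum. Along a subsequence they converge to some $\chi_i\ge0$, and their sum converges to $d+\sum_i\chi_i$ with $d\ge0$. Passing to the limit in $\prod_i(1+ux_i(\lambda)/c)$ gives
\begin{equation}\label{entire}
\sum_{r\ge0}\theta^{-r^2}Z_ru^r=e^{du}\prod_i(1+u\chi_i).
\end{equation}
This determines $d$ and $(\chi_i)$, so the whole sequence converges.

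By \eqref{moments} and the Cauchy determinant formula, the expectation of \eqref{entire} is $\det(I+uK)_{L^2(\R)}$, where
$$K(y,y')=\frac{e^{-T(y^2+y'^2)/4}}{2\pi(\theta+\ii(y-y'))}.$$
This kernel is continuous and positive semidefinite with finite trace, so the determinant is $e^{o(u)}$ as $u\to+\infty$. Hence $d=0$ almost surely. Since $Z_r>0$ for all $r$, every $\chi_i$ is positive. Setting $a_i=\log\chi_i$ completes the proofs of Theorems \ref{T1} and \ref{T2}.

\section{Degenerations}

Definition \ref{regime} allows the parameters $\theta$ and $T$ of the Plancherel process to vary with $\eps$ and converge. A diagonal argument therefore gives the continuity in Theorem \ref{T3}.

For $q=t$ the Plancherel process is the Schur process with parameters $Le^{\pm\eps s}$. By \cite{PS}, \cite{BO}, $L^{-1/3}(\lambda_i(s)-2L)$ converges to $\mathcal A_i(\tau)$ when $\eps sL^{1/3}\to\tau$. Here $\eps L^{1/3}\to(T/2)^{1/3}$ and $\log c=4L\sinh(\eps/2)=2L\eps+T/24+o(1)$. This proves Theorem \ref{T3}(II).

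\subsection{The KPZ line ensemble}

Place independent inverse Gamma$(\gamma)$ weights on $\mathbb Z_{>0}^2$. Let $\tau_r(M,M')$ be the partition function of $r$ disjoint up--right paths from $(1,k)$ to $(M,M'-r+k)$, $1\le k\le r$. We use two known limit transitions.

\begin{enumerate}[(a)]
\item Let $t=0$. For $|n|<N$ let $\rho_n^\pm$ consist of $N\pm n$ variables equal to $q^{\gamma/2}$. As $\eps\to0$, the variables $\eps^{r(2N-r)}q^{-\lambda_1^n-\dots-\lambda^n_r}$ converge to $\tau_r(N+n,N-n)$, jointly in $n$ and $r\le N-|n|$.
\item Let $N\to\infty$, $\gamma=\sqrt{8N/T}$ and $4n/\gamma\to X$. Then $\tau_r(N+n,N-n)$ divided by its mean converges to $\widetilde\cZ_r(T,X)$, jointly for finitely many $r$ and $X$.
\end{enumerate}

Statement (a) is the convergence of the $q$--randomized RSK dynamics to the geometric RSK correspondence \cite[Section 8]{MP}, cf.\ \cite[Section 4.2]{BC}, \cite{COSZ}. Each elementary update of that dynamics implements the skew Cauchy identity, so along a down--right path its law is \eqref{process}. Statement (b) is the intermediate disorder limit of \cite{AKQ} and \cite{CN}. The paths are forced in two corner triangles, whose normalized weights tend to $1$, and between these they are non--intersecting random walk bridges. The $L^2$ convergence of their correlation functions, with summable bounds, is proved in \cite{CN}. It gives (b) for our triangular array of weights by the polynomial chaos theorem of \cite{CSZ}.

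\begin{proof}[Proof of Theorem \ref{T3}(I)]
Take the process in (a) with the scaling in (b), and let $\eps=\eps(N)\to0$ sufficiently fast. With $A=(\gamma-1)/2$,
$$
\HH(q^{-1/2}e^{\eps\zeta};\rho_n^+)\,\HH(q^{-1/2}e^{-\eps\zeta};\rho_n^-)=\big(1-e^{-\eps(A-\zeta)}\big)^{-N-n}\big(1-e^{-\eps(A+\zeta)}\big)^{-N+n}.
$$
Divided by its value at $0$, this converges to $e^{T\zeta^2/2+X\zeta}$. On the domains in \eqref{wconv} the ratio is bounded by $C(1+c'|\operatorname{Im}\zeta|^2/N)^{-N}$ with $c'>0$. So these unbalanced processes are in the regime $(\infty,T)$ at $s=X/T$, and Proposition \ref{Pmom} applies.

By (a) and (b), $Z_r^\eps(\lambda^n)$ is a deterministic multiple of a variable converging to $\widetilde\cZ_r(T,X)$. The multiple is bounded, by tightness. By uniform integrability it converges to the first moment in \eqref{moments}, which is the Gaussian integral $m_r$. Thus $Y_r(s)=m_r\widetilde\cZ_r(T,Ts)$ satisfies \eqref{moments}.

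The chain $(\lambda^n)$ is Markov and invariant under $n\mapsto-n$. Given $\lambda^0$, its two halves are therefore independent and identically distributed. This gives reflection invariance and the positivity condition for $Y$. Stationarity follows from the shear invariance of white noise and of Brownian bridges. By Theorem \ref{T1}, $Y$ has the law of $Z$.

Finally let $\theta\to\infty$, and assume by Skorokhod's theorem that the $Z_k(s_j)$ converge almost surely. We have
$$
\theta^{-r(r-1)}\prod_i\big(1+u\theta^{2r-1}e^{a_i}\big)=\sum_k\theta^{-(k-r)(k-r+1)}Z_ku^k.
$$
The coefficients are log--concave by Newton's inequalities, so the series converges locally uniformly to $Z_{r-1}u^{r-1}+Z_ru^r$. By Hurwitz's theorem its $r$th zero $-\theta^{1-2r}e^{-a_r}$ tends to $-Z_{r-1}/Z_r$.
\end{proof}

\subsection{Fredholm determinants}

The next lemma is a version of the independence of one Macdonald parameter used in \cite{B}.

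\begin{lemma}\label{Lindep}
For $v\ge0$, the average of
$$G_\lambda(v)=\prod_{j\ge1}\frac{1+vq^{-j}t^{\lambda'_j}}{1+vq^{-j}}$$
under the Plancherel measure depends on $(t,L)$ only through $(1-t)L$.
\end{lemma}
\begin{proof}
The coefficients on both sides of \eqref{single} are rational in $(q,t)$, so we may replace $(q,t)$ by $(1/t,1/q)$. After this replacement,
$$\sum_r(v/q)^re_r(x(\lambda'))=G_\lambda(v)\sum_r(v/q)^re_r(x(\varnothing))$$
as power series in $v$. The last sum does not involve $t$, and neither does the determinant in \eqref{single}.

Let $L'=L(1-t)/(1-q)$. By \cite[VI, (4.14) and (5.1)]{M}, the Plancherel weight of $\lambda$ equals $P_{\lambda'}(X)Q_{\lambda'}(Y)$ at the new parameters, where $X$ and $Y$ are Plancherel specializations with parameters $L'$ and $qL'/t$. The product of the two factors $\HH$ in \eqref{single} becomes $\exp(-(1-t)L(v_k/q+1/v_k))$.

This proves the claim for formal series in $v$ and $L$. The coefficient of each power of $L$ is rational in $v$, and the series in $L$ is entire because $0<G_\lambda(v)\le1$. The case $t=0$ follows by continuity.
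\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Take $v=u/c$. At fixed $T$ and $\eps$, neither $(1-t)L$ nor $c$ depends on $t$. So $\E G_\lambda(v)$ is the same for $t=0$ and $t=q^\theta$.

For $t=0$ we have $-\log G_\lambda=\sum_{j\le\lambda_1}\log(1+vq^{-j})$ and $vq^{-\lambda_1}=\eps uZ_1^\eps$. Hence $-\log G_\lambda=uZ_1^\eps+o(1)$ in probability. By Theorems \ref{T2} and \ref{T3}(I), $\E G_\lambda\to\E e^{-u\cZ(T,0)}$.

For $t=q^\theta$,
$$-\log G_\lambda=\sum_i\sum_{j\le\lambda_i}\log\frac{1+vq^{-j}t^{i-1}}{1+vq^{-j}t^i}.$$
The $i$th inner sum is a Riemann sum converging to $\theta\log(1+ue^{a_i})$, and it is at most $Cu\,x_i(\lambda)/c$. Since $d=0$ in Section \ref{Sparticles}, the sum over $i$ converges as well. Bounded convergence finishes the proof.
\end{proof}

\subsection{General $\beta$ random matrices}

Let $\theta<\infty$, $t=q^\theta$ and $h=T^{1/3}$. We compare two Macdonald measures with $\rho^+=\rho^-=\rho$, and for both we put $c=\HH(q^{-1/2};\rho)^2$.
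\begin{enumerate}
\item[(P)] The Plancherel measure, with $2L(1-t)q^{-1/2}\eps^2=h^3$.
\item[(L)] The measure with $\rho=q^{(\alpha+1)/2}(1,t,t^2,\dots)$, where $\alpha=\sqrt8\,h^{-3/2}$.
\end{enumerate}
For $\mathbf k=(k_1,\dots,k_m)$, let $\mathsf m^{\rm P}_h(\mathbf k)$ and $\mathsf m_h^{\rm L}(\mathbf k)$ be the limits of $\E\prod_jp_{k_j}(x(\lambda)/c)$ as $\eps\to0$. The first one is $\E\prod_j\sum_ie^{k_ja_i(0)}$. The second is related to the Laguerre ensemble $\ell_1<\dots<\ell_N$, with density proportional to $\prod_i\ell_i^\alpha e^{-\ell_i}\prod_{i<j}|\ell_i-\ell_j|^{2\theta}$.

\begin{lemma}\label{Llag}
Let $\chi_i=\alpha^2/(4\theta N\ell_i)$. If $\sum_jk_j<\alpha$, then $\mathsf m^{\rm L}_h(\mathbf k)$ exists and equals $\lim_{N\to\infty}\E\prod_jp_{k_j}(\chi)$.
\end{lemma}
\begin{proof}
The symmetry \cite[VI, (6.6)]{M}, with $q,t$ inverted and the number of variables sent to infinity, reads $P_\lambda(x(\varnothing))P_\mu(x(\lambda))=P_\mu(x(\varnothing))P_\lambda(x(\mu))$. Summing against $Q_\lambda(q^{\alpha+1}x(\varnothing))$ gives, for $|\mu|<\alpha$,
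$$\E P_\mu(x(\lambda))=P_\mu(1,t,t^2,\dots)\prod_{(i,j)\in\mu}\big(1-q^{\alpha+1-j}t^{i-1}\big)^{-1}.$$
Kadell's integral for Jack polynomials \cite[Chapter 12]{Fo} gives
$$\E P^{\rm Jack}_\mu(\ell_1^{-1},\dots,\ell_N^{-1})=P^{\rm Jack}_\mu(1^N)\prod_{(i,j)\in\mu}\big(\alpha+1-j+\theta(i-1)\big)^{-1}.$$
By \cite[VI, (6.17) and (10.20)]{M}, both $\eps^{|\mu|}P_\mu(1,t,\dots)$ and $(\theta N)^{-|\mu|}P_\mu^{\rm Jack}(1^N)$ tend to the product of $(\mathrm{arm}+\theta\,\mathrm{leg}+\theta)^{-1}$ over the boxes of $\mu$. It remains to note that $c\sim4/(\eps\alpha)^2$ and $P_\mu\to P_\mu^{\rm Jack}$.
\end{proof}

\begin{proposition}\label{Pcompare}
If $h\to0$ and $hk_j\to\sigma_j>0$, then $\mathsf m^{\rm P}_h(\mathbf k)$ and $\mathsf m^{\rm L}_h(\mathbf k)$ stay bounded and their difference tends to $0$.
\end{proposition}

The proof expands high powers of a Lax operator around a killed random walk. Lax operators in coherent states were used for Jack measures in \cite{Mo}, and related edge expansions appear in \cite{GSh}, \cite{GXZ}, \cite{X}. We need the following identity \cite{Ne}, \cite{NS}. Define operators $\xi_n$ on $\Lambda$ and symmetric functions $\mathsf q_k$ by
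$$
\sum_n\xi_nz^n=e^{\sum_k\gamma_kz^kb_k^\dagger}\,e^{\sum_k\gamma_kz^{-k}b_k},\quad\gamma_k^2=\frac{(1-t^k)(q^{-k}-1)}k,\qquad
\sum_k\mathsf q_k(x)u^k=\prod_i\frac{1-tux_i}{1-ux_i}.
$$
Then, with $n_0=n_k=0$,
\begin{equation}\label{lax}
\sum_{n_1,\dots,n_{k-1}\ge0}(t/q)^{n_1+\dots+n_{k-1}}\,\xi_{n_{k-1}-n_k}\cdots\xi_{n_1-n_2}\xi_{n_0-n_1}P_\lambda=\mathsf q_k(x(\lambda))P_\lambda.
\end{equation}

\begin{proof}[Proof of Proposition \ref{Pcompare}]
As $\eps\to0$ we have $\mathsf q_k/(\theta\eps)\to p_k$ in $\Lambda$. So it suffices to study $\E\prod_j\mathsf q_{k_j}(x(\lambda)/c)/(\theta\eps)$, with one $\eps=\eps(h)$ for both measures, chosen as small as we wish.

\smallskip\noindent{\bf Step 1: the expansion.}
Write $c^{-1}\HH(q^{-1/2}z;\rho)\HH(q^{-1/2}/z;\rho)=\sum_n\nu(n)z^n$. In both cases $\nu$ is a symmetric probability distribution on $\mathbb Z$. Place the site $n$ at $y=\eps n/h$, and identify $\ell^2(\mathbb Z_{\ge0})$ with step functions in $L^2(\R_+,dy)$. Let $S$ be the shift $n\mapsto n+1$. Let $K$ be convolution with $\nu$, compressed to $n\ge0$. Let $\delta$ be the step function of integral $1$ at $n=0$; we also view it as the map $\psi\mapsto\psi\otimes\delta$. On $\cF_\eps\otimes\ell^2(\mathbb Z_{\ge0})$ put
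$$
V=\exp\Big(\sum_k\gamma_k\,b_k\otimes S^k\Big),\qquad 1+hB=Ve^{(1-\theta)hy}V^*,\qquad\Phi_j=h^{-1/2}K^jV\delta.
$$
Conjugation by $\cU$ multiplies $\sum_n\xi_nz^n$ by $c\sum_n\nu(n)z^n$. Hence \eqref{lax} shows that our average equals $\theta^{-m}\langle\Omega,O_{k_1}\cdots O_{k_m}\Omega\rangle$, where
\begin{equation}\label{dyson}
\begin{split}
O_k&=h^{-1}\delta^*V^*K\big((1+hB)K\big)^{k-1}V\delta\\
&=\Phi^*_{\lfloor k/2\rfloor}\Phi_{\lceil k/2\rceil}+\sum_{n\ge1}h^n\sum_{\substack{j_0+\dots+j_n=k\\ j_i\ge1}}\Phi_{j_0}^*BK^{j_1}B\cdots K^{j_{n-1}}B\,\Phi_{j_n}.
\end{split}
\end{equation}
The equality holds first for formal series in a dilation parameter of $\rho$. Once the normalizing constants are cleared, all coefficients are nonnegative, so it holds numerically. Note that $V$ and $B$ are the same for (P) and (L).

\smallskip\noindent{\bf Step 2: bounds on $V$ and $B$.}
Both commute with $R=y+\cH_\eps/h$. On $\cF_\eps$ alone, let $R$ mean $\cH_\eps/h$. Write $V=e^{-\cH_\eps/2}e^Ae^{\cH_\eps/2}$, where $A=\sum_kq^{k/2}\gamma_k\,b_k\otimes S^k$ and $q^k\gamma_k^2\le\theta\eps^2k$.

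On the subspace $R\le M$ the degree $\sum_kkb_k^\dagger b_k$ is at most $hM/\eps$. The Cauchy--Schwarz inequality gives $\|A\|\le\sqrt\theta\,hM$ there. The vectors $S^k\delta$ are orthogonal with squared norm $h/\eps$, so also $\|A\delta\|\le h\sqrt{\theta M}$. Therefore
\begin{equation}\label{Bbound}
\|Be^{-\eta R}\|\le C/\eta\quad\text{for }\eta\ge Ch,\qquad\|(V-1)\delta e^{-R}\|\le Ch.
\end{equation}

\smallskip\noindent{\bf Step 3: the killed walk.}
Put $u_j=h^{-1/2}K^j\delta$. We claim that for $1\le j\le C/h$ and $|\omega|\le h^{-1/2}/10$,
\begin{equation}\label{walk}
\|e^{\omega y}K^je^{-\omega y}\|\le e^{jh\omega^2},\qquad\|e^{\omega y}u_j\|\le C(jh)^{-3/4}e^{C\omega^2}.
\end{equation}
We also claim that if $jh\to\tau>0$, then $K^j\mathbf 1_{y\le M}$ and $u_j$ converge in norm, to limits common to (P) and (L).

For fixed $h$ and $\eps\to0$, the density of $\nu$ converges, uniformly and in the relevant weighted $L^1$ norms, to a density of variance $h$. It is Gaussian for (P) and two--sided exponential for (L). Only finitely many $j$ occur for each $h$, so it suffices to prove the claims for the walks $(\mathsf S_j)$ with these continuous steps.

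The first bound holds because $\E e^{\omega\mathsf S_1}\le(1-h\omega^2/2)^{-1}$. For the second we may assume $\omega\ge0$. Tilt the steps by $e^{2\omega y}$. Under the tilted law let $\pi_j$ be the probability that $\mathsf S_1,\dots,\mathsf S_j>0$, and let $\varrho_i$ be the probability that $\mathsf S_i>0$. Then $\varrho_i\le\frac12+C\omega\sqrt{ih}$. The Sparre Andersen identity \cite[Section XII.7]{Fe} reads $\sum_j\pi_jz^j=\exp(\sum_i\varrho_iz^i/i)$. Differentiating it gives
$$j\pi_j\le\sum_{i<j}\pi_i\le\exp\Big(\sum_{i\le j}\varrho_i/i\Big)\le C\sqrt j\,e^{C\omega}.$$
Undoing the tilt, $\int e^{2\omega y}K^j\delta\,dy\le Cj^{-1/2}e^{C\omega^2}$. Dropping the constraint on the second half of the steps gives $\|K^j\delta\|_\infty\le Cj^{-1/2}(jh)^{-1/2}$. These two bounds imply the second inequality in \eqref{walk}.

By Donsker's theorem, the self--adjoint operators $K^j$ converge strongly to the Dirichlet heat semigroup at time $\tau$. Since $0\le K\le1$, we have $\langle K^jf,(1-K)K^jf\rangle\le\|f\|^2/j$. The Fourier multiplier of $1-\nu$ is at least $c'\min(hp^2,1)$. So the Fourier tails of $K^jf$ are uniformly small, and for $f$ supported in $[0,M]$ its spatial tails are small by \eqref{walk}. This compactness upgrades the convergence of $K^j\mathbf 1_{y\le M}$ to norm convergence.

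For $\omega=0$ we have $\pi_j\sim(\pi j)^{-1/2}$ in both cases. The walk conditioned to stay positive converges to the Brownian meander \cite{Bo}. Hence $u_j$ converges weakly to a common limit. The identity $u_j=K^{\lceil j/2\rceil}u_{\lfloor j/2\rfloor}$ and \eqref{walk} make this convergence strong.

\smallskip\noindent{\bf Step 4: summation.}
Write $\Phi_j\psi=\psi\otimes u_j+h^{-1/2}K^j(V-1)\delta\psi$. By \eqref{Bbound} and \eqref{walk},
$$\|e^{\omega R}\Phi_je^{-(\omega+1)R}\|\le C(jh)^{-3/4}e^{C\omega^2},$$
and the second summand contributes only $O(\sqrt h\,e^{C\omega^2})$. Taking adjoints gives the same bound for $\Phi_j^*$.

Expand $\langle\Omega,O_{k_1}\cdots O_{k_m}\Omega\rangle$ by \eqref{dyson}, and consider the terms with $n\le C/h$ factors $B$ in total. Put $\eta=c_0/\sqrt{n+1}$. Insert weights $e^{\omega R}$ between the factors, starting with $\omega=2m+n\eta$ on the right, where $R\Omega=0$. Lower $\omega$ by $\eta$ at each $B$, and by $1$ at each $\Phi$ or $\Phi^*$. If $c_0$ is small, all these $\omega$ are admissible in \eqref{walk}.

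The factors $B$ contribute at most $(C\sqrt{n+1})^n$, and the exponentials in $\omega^2$ contribute $C^{n+1}$. The function $\tau^{-3/4}$ is integrable at $0$, so the sums over the $j_i$ contribute $C^{n+1}/n!$. The resulting bound is summable in $n$, uniformly in $h$. This proves boundedness.

Now fix $n$. The terms in which some $hj_i$ is small have a small total. In the remaining terms, replace the factors $K^j$ and $u_j$ of (P) by those of (L), one at a time. By step 3, each difference tends to $0$ in the weighted norms if we lower $\omega$ by one more unit at that place. Dominated convergence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(III)]
The hard edge limit \cite{RR} and the hard--to--soft transition \cite{RR}, \cite{DLV} state, in our normalization, that
$$\big(h^{-1}\log\chi_i\big)_{i\ge1}\to\big((\theta^2/2)^{1/3}\mathfrak a^\beta_i\big)_{i\ge1}$$
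in distribution, as $N\to\infty$ and then $h\to0$. Choose $N=N(h)$ growing fast enough for this and for Lemma \ref{Llag}.

Let $(y_i)$ stand for either $(h^{-1}a_i(0))$ or $(h^{-1}\log\chi_i)$. By Proposition \ref{Pcompare}, $\sum_ie^{\sigma y_i}$ has bounded moments for every $\sigma>0$. Also
$$\sum_{i>n}e^{\sigma y_i}\le n^{-1}\Big(\sum_ie^{\sigma y_i/2}\Big)^2.$$
So along any subsequence on which $(y_i)$ converges in distribution in $[-\infty,\infty)^{\mathbb N}$, the averages $\E\prod_j\sum_ie^{hk_jy_i}$ converge to those of the limit.

By Proposition \ref{Pcompare} again, every limit point of $(h^{-1}a_i(0))$ has the same averages $\E\prod_j\sum_ie^{\sigma_jy_i}$ as $((\theta^2/2)^{1/3}\mathfrak a^\beta_i)$, for all $\sigma_j>0$. These are the Laplace transforms of the moment measures, so the moment measures agree.

They determine the law, because the number of $\mathfrak a_i^\beta$ above a given level has a geometric tail. Indeed, by \cite{RRV} it is the number of explosions of the Riccati diffusion. After each explosion, the probability of another one is at most the probability of the first, which is less than $1$.
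\end{proof}

\end{document}
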